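\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\allowdisplaybreaks
\newcommand{\fE}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lin}{\operatorname{line}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Fourier restriction to determinantal cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Fourier restriction conjecture, including the scaling line, for compact pieces of the smooth part of the cone of singular real $n\times n$ matrices, for every $n\ge4$. This hypersurface has $n-1$ positive and $n-1$ negative principal curvatures; when $n=2$ it is the hyperbolic cone studied by Lee and Bruce. We also prove the conjecture for hypersurfaces in $\R^N$ with $d$ nonzero principal curvatures of arbitrary signs, under a pointwise condition that is generic when $N\ge3d$.
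\end{abstract}
\maketitle

\section{Introduction}

The subject of this article is the restriction problem for the determinantal cone
\[
\Gamma_n:=\{\Xi\in\R^{n\times n}:\operatorname{rank}\Xi=n-1\},
\]
the smooth part of the hypersurface $\det\Xi=0$. At each point, $n-1$ of its principal curvatures are positive, $n-1$ are negative, and the rest vanish.

Let $S\subset\R^N$ be a smooth hypersurface with exactly $d$ nonzero principal curvatures at every point. Fix a compact $S_0\subset S$ with nonempty interior, and let $\fE f(X):=\int_{S_0}e^{iX\cdot\Xi}f(\Xi)\,dS(\Xi)$. The restriction conjecture for $S$ says that $\fE$ is of strong type $(p,q)$ precisely when
\begin{equation}\label{range}
q>q_0:=2+\frac2d\qquad\text{and}\qquad q\ge\frac{d+2}{d}\,p'.
\end{equation}
Greenleaf \cite{Greenleaf} proved the estimates with $q\ge2+4/d$. The light cones in $\R^3$, $\R^4$ and $\R^5$ were treated by Barcel\'o \cite{Barcelo}, Wolff \cite{Wolff} and Ou--Wang \cite{OW}. A proof of the conjecture for elliptic paraboloids in all dimensions has recently been announced by OpenAI; see the account in \cite{Wang}.

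Much less is known when the curvatures have both signs. For $\Gamma_2$, Lee \cite{Lee} obtained the interior of the range \eqref{range} and Bruce \cite{Bruce} the scaling line. For negatively curved surfaces in $\R^3$, see \cite{Stovall,DW,GLX,CS}. We know of no indefinite hypersurface with $d\ge3$ for which the conjecture has been proved in the literature. Our main result supplies a family of them, of split signature.

\begin{theorem}\label{thm1}
If $n\ge4$, the restriction conjecture holds for $\Gamma_n$. That is, $\fE$ is of strong type $(p,q)$ if and only if $q>2+\frac1{n-1}$ and $q\ge\frac n{n-1}p'$.
\end{theorem}

Part of the proof applies to a large class of hypersurfaces. In suitable linear coordinates, the normal lines of $S$ near a given point are spanned by vectors $(1,u,\psi(u))$, where $u\in\R^d$ and $\psi$ takes values in $\R^{N-d-1}$. Consider the condition
\begin{equation}\label{nondeg}
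D^2\psi(u)(w,w')\ne0\quad\text{for all nonzero }w,w'\in\R^d.
\end{equation}
It says that the second fundamental form of the Gauss image, viewed in projective space, has no zero divisors.

\begin{theorem}\label{thm2}
If $d\ge2$ and \eqref{nondeg} holds at every point of $S_0$, then the restriction conjecture holds for $S$, whatever the signs of the principal curvatures.
\end{theorem}

Condition \eqref{nondeg} is open. The pairs of lines $(\R w,\R w')$ depend on $2d-2$ parameters, so it holds for almost every value of $D^2\psi(u)$ once $N-d-1\ge2d-1$, that is, once $N\ge3d$. It also holds for the symmetric $(d+1)\times(d+1)$ matrices of rank $d$, where $\psi(u)=u\otimes u$ and every signature occurs. It fails for $\Gamma_n$.

The cone $\Gamma_n$ is foliated by hyperbolic paraboloids of split signature in $\R^{2n-1}$, so the slicing argument of \cite{Nicola} transfers their estimates to $\Gamma_n$. The known results for those paraboloids \cite{Barron,HI,Li} are far from the conjectured range. Lee and Vargas \cite{LV} proved bilinear estimates in the presence of several flat directions, with the exponent of Wolff's theorem for a cone with $d$ curvatures. Our gain comes from using the flat directions. For this reason the method does not reach the hyperbolic paraboloids themselves, or the quadratic cones with $d\ge3$. It gives only a partial result for $\Gamma_3$; see Remark \ref{rem3}.

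\medskip
\noindent{\bf Terminology and notation.} We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on the hypersurface, the exponents, and any parameters or cubes that have been fixed, but not on the functions and sets being estimated. We put $\langle y\rangle:=1+|y|$. If $Q$ is a cube, $cQ$ is its concentric dilate. The line through two distinct points is $\lin(a,a')$. For $\Gamma_n$ we write $m:=n-1$, so that $d=2m$.

\medskip
\noindent{\bf Outline of the proof.} The Fourier transform of surface measure concentrates near the cone of normals of $S$. In Section \ref{sec2} we combine this with the $TT^*$ method of Tomas \cite{Tomas}: if $|\fE f|$ is large on a set $E$, then many pairs of points of $E$ differ by an almost normal vector. We regard these pairs as the edges of a graph and bound $|E|$ from below by counting paths, in the spirit of the K\H{o}v\'ari--S\'os--Tur\'an theorem and of Christ's method of refinements \cite{Christ}.

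Under \eqref{nondeg}, two points have at most a curve of common neighbors. Counting paths of length two then gives the bilinear estimate needed for Theorem \ref{thm2} (Section \ref{sec3}). For $\Gamma_n$ the common neighbors form a surface, and one dimension is lost. We recover it in Section \ref{sec4}. Either a further branch of the path cuts the surface down to a curve, or the graph contains a cluster whose edge directions lie near a proper subvariety; such a cluster must be a small part of $E$. This alternative is reminiscent of the one used by Katz and Zahl \cite{KZ} for the Kakeya problem.

In Section \ref{sec5} we pass to linear estimates by the arguments of Bourgain--Guth \cite{BG} and Tao--Vargas--Vega \cite{TVV}. On the scaling line we use the decomposition by fiber length and the fourth-power expansion from \cite{Vargas,Stovall,Bruce}, with the Cauchy--Schwarz inequality in place of the inverse theorem of \cite{Stovall,Bruce}.

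\section{Level sets and the cone of normals}\label{sec2}

This section puts $S$ in a normal form and proves the basic inequality for level sets.

Locally, $S$ is a graph $\xi_0=\phi(\xi,\sigma)$ with $\xi\in\R^d$ and $D^2_\xi\phi$ invertible. Set $u:=-\nabla_\xi\phi$ and $\Phi(u,\sigma):=-\phi-u\cdot\xi$. Up to sign, $D^2_\sigma\Phi$ is the Schur complement of $D^2_\xi\phi$ in $D^2\phi$, which vanishes because $D^2\phi$ has rank $d$. Hence
\[
\Phi(u,\sigma)=\psi_0(u)+\sigma\cdot\psi(u).
\]
The hypersurface is parametrized by $(u\cdot\nabla\Phi-\Phi,-\nabla\Phi,\sigma)$, where $\nabla=\nabla_u$, and its normal is $(1,u,\psi(u))$. Writing $X=(t,x,s)$, we may thus take
\begin{equation}\label{op}
\fE f(X)=\iint e^{i(s\cdot\sigma-t\Phi-(x-tu)\cdot\nabla\Phi)}f(u,\sigma)\,du\,d\sigma .
\end{equation}

The substitution $u=u_0+\lambda v$ replaces $\Phi$ by
$\lambda^{-2}[\Phi(u_0+\lambda v,\sigma)-\Phi(u_0,\sigma)-\lambda v\cdot\nabla\Phi(u_0,\sigma)]$,
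which has the same form. If $\fE'$ is the corresponding operator and $f'(v,\sigma):=f(u_0+\lambda v,\sigma)$, then
\begin{equation}\label{scale1}
\begin{gathered}
|\fE f(X)|=\lambda^d|\fE'f'(X')|,\\
X':=\big(\lambda^2t,\ \lambda(x-tu_0),\ s-t\psi(u_0)-D\psi(u_0)(x-tu_0)\big).
\end{gathered}
\end{equation}
This map has Jacobian $\lambda^{d+2}$ and preserves the quantity $s-t\psi(x/t)$.

After localizing and rescaling, $f$ is supported in $[0,1]^d\times\Sigma$, with $\Sigma$ a ball. We may assume that $|\nabla\Phi(u,\sigma)-\nabla\Phi(u',\sigma)|\gtrsim|u-u'|$ for $u,u'$ in a large cube and $\sigma$ in a ball $\Sigma^*$ slightly larger than $\Sigma$. Under \eqref{nondeg} we may also assume that
\begin{equation}\label{nondeg2}
|(D\psi(u)-D\psi(u'))w|\gtrsim|u-u'||w|.
\end{equation}
These bounds and the bounds on the derivatives of $\Phi$ survive rescaling, so all our estimates are uniform in $u_0$ and $\lambda\le1$.

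For $\Gamma_n$, take $u=(a,b)\in\R^m\times\R^m$ and $\Phi=a^T\sigma b$, where $\sigma$ is an $m\times m$ matrix close to the identity. Then $\psi(a,b)=a\otimes b$ and
\[
\Xi=\begin{pmatrix}a^T\sigma b&-a^T\sigma\\-\sigma b&\sigma\end{pmatrix},\qquad
X=\begin{pmatrix}t&x_b^T\\x_a&s\end{pmatrix}.
\]
The normal is the rank-one matrix $\hat a\otimes\hat b$, where $\hat a:=(1,a)$. Since $GL_n\times GL_n$ acts linearly and transitively on $\Gamma_n$, this one chart suffices. The same action rescales $a$ and $b$ separately. Suppose that $f$ is supported over $\tau=(a_0+\alpha[0,1]^m)\times(b_0+\beta[0,1]^m)$, and let $f'$ be its rescaling to the unit cube. Then
\begin{equation}\label{scale2}
\fE f(X)=|\tau|\,\fE f'(X'),\qquad
X':=\begin{pmatrix}\alpha&0\\-a_0&I\end{pmatrix}X\begin{pmatrix}\beta&-b_0^T\\0&I\end{pmatrix}.
\end{equation}
Here $t'=\alpha\beta t$, and the Jacobian is $(\alpha\beta)^n=|\tau|^{(d+2)/d}$.

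Fix a large exponent $L>N$. For $U\subset\R^d$ and $r>0$, define the even function
\[
k_{U,r}(X):=|t|^{-d/2}\,\langle s-t\psi(x/t)\rangle^{-L}\,\chi_U(x/t)\,\chi_{\{|t|\ge r\}}.
\]

\begin{lemma}\label{lemTT}
Let $\eps>0$, $0<\lambda\le1$ and $r\ge\lambda^{-2-\eps}$. Let $\mathcal Q$ be a set of cubes from a grid of side $\lambda$, each meeting $[0,1]^d$, and let $U:=\bigcup_{Q\in\mathcal Q}2Q$. If $f$ is supported in $(\bigcup\mathcal Q)\times\Sigma$ and $|\fE f|\ge h$ on a set $E$ of finite measure, then
\[
h^2|E|\lesssim\|f\|_2^2\Big(r+\operatorname*{ess\,sup}_{X\in E}\int_Ek_{U,r}(X-Y)\,dY\Big),
\]
uniformly in $\lambda$, $r$ and $\mathcal Q$.
\end{lemma}

\begin{proof}
Let $\varphi_Q\ge0$ be a bump function adapted to $\frac32Q\times\Sigma^*$ and equal to $1$ on $Q\times\Sigma$. We claim that, for $|t|\ge\lambda^{-2}$ and any $L'$,
\begin{equation}\label{kernel}
|\fE\varphi_Q(X)|\lesssim|t|^{-d/2}\langle s-t\psi(x/t)\rangle^{-L}\chi_{2Q}(x/t)+\lambda^d\langle X'\rangle^{-L'},
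\end{equation}
where $X'$ is as in \eqref{scale1} with $u_0\in Q$. By rescaling we may take $\lambda=1$. The $u$-gradient of the phase in \eqref{op} is $-D^2_u\Phi\,(x-tu)$. If $x/t\notin2Q$, we get the second term by integrating by parts in $u$, or in $\sigma$ when $|s|\gg|(t,x)|$.

If $u_*:=x/t\in2Q$, the phase equals $\sigma\cdot(s-t\psi(u_*))-t\psi_0(u_*)+tP$, where
\[
P:=\Phi(u_*,\sigma)-\Phi(u,\sigma)-(u_*-u)\cdot\nabla\Phi(u,\sigma).
\]
The only critical point of $P$ in $u$ is $u_*$, and it is nondegenerate. Moreover, $P$ is affine in $\sigma$, and $\partial_\sigma P$ vanishes to second order at $u_*$. So $j$ derivatives in $\sigma$ of $\int e^{itP}\varphi_Q\,du$ produce at most $j$ powers of $t$, each with a factor vanishing to second order. By stationary phase \cite[Ch.~VIII]{Stein}, all these derivatives are $O(|t|^{-d/2})$. Integration by parts in $\sigma$ now gives \eqref{kernel}.

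Let $K:=\sum_Q\fE\varphi_Q$. Choose $g$ with $|g|=\chi_E$ and $\bar g\,\fE f=\chi_E|\fE f|$. By the Cauchy--Schwarz inequality,
\[
h^2|E|^2\le\|f\|_2^2\,|\langle K*g,g\rangle|.
\]
For each $t$, convolution with $K(t,\cdot)$ is a bounded Fourier multiplier. So the part of $K$ with $|t|<r$ contributes $O(r|E|)$. On $|t|\ge r$, the error terms in \eqref{kernel} have total $L^1$ norm $O(\lambda^{-d-2}(\lambda^2r)^{N-L'})$, which is $O(1)$ for large $L'$. The main terms sum to $O(k_{U,r})$.
\end{proof}

Write $A:=h^2|E|/\|f\|_2^2$. Taking $\lambda=1$ and $r$ a small multiple of $A$, we get
\begin{equation}\label{ST}
|E|\gtrsim A^{1+d/2}\qquad\text{whenever $A$ is large.}
\end{equation}
Since $h\lesssim\|f\|_2$, in all cases $|E|\lesssim(\|f\|_2/h)^{2+4/d}$, the weak form of Greenleaf's theorem.

The conditions \eqref{range} are necessary. The second follows from \eqref{scale1} as $\lambda\to0$. For the first, stationary phase gives $|\fE\varphi_Q|\gtrsim|t|^{-d/2}$ when $|t|$ is large, $x/t\in Q$ and $|s-t\psi(x/t)|$ is small.

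\section{Bilinear estimates from paths of length two}\label{sec3}

Here we treat both theorems together. Put $\kappa:=0$ in the setting of Theorem \ref{thm2} and $\kappa:=1$ for $\Gamma_n$, $n\ge3$.

\begin{definition}
When $\kappa=0$, two cubes $Q_1,Q_2\subset[0,1]^d$ are \emph{separated} if $5Q_1$ and $5Q_2$ are at positive distance. When $\kappa=1$, we require this of their projections to the $a$-variable and also of their projections to the $b$-variable.
\end{definition}

For separated cubes and $u_i\in5Q_i$, the map $D\psi(u_1)-D\psi(u_2)$ is bounded below on a subspace of codimension $\kappa$. For $\kappa=0$ this is \eqref{nondeg2}. For $\kappa=1$ the map is $(w,w')\mapsto w\otimes(b_1-b_2)+(a_1-a_2)\otimes w'$, whose kernel is a line.

\begin{lemma}\label{lemconv}
If $Q_1,Q_2$ are separated, then $k_{5Q_1,r_1}*k_{5Q_2,r_2}\lesssim(r_1r_2)^{(1+\kappa-d)/2}$.
\end{lemma}

\begin{proof}
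Fix $X=(t,x,s)$ and write $t_2=t-t_1$, $x_2=x-x_1$. After integration in $s_1$, the convolution at $X$ is comparable to
\begin{equation}\label{conv}
\iint|t_1t_2|^{-d/2}\langle s-G\rangle^{-L}\,dx_1\,dt_1,\qquad G:=t_1\psi(x_1/t_1)+t_2\psi(x_2/t_2),
\end{equation}
taken over $|t_i|\ge r_i$ and $u_i:=x_i/t_i\in5Q_i$. For fixed $t_1$ we have $D_{x_1}G=D\psi(u_1)-D\psi(u_2)$. Subdividing the cubes, we may assume that this derivative stays close to a fixed matrix, which is bounded below on a subspace $V$ of codimension $\kappa$.

The variable $x_1$ ranges over a convex set of diameter $O(\min|t_i|)$, and $|G(x_1)-G(\tilde x_1)|\gtrsim|x_1-\tilde x_1|$ when $x_1-\tilde x_1\in V$. Hence $\int\langle s-G\rangle^{-L}dx_1\lesssim|t_1t_2|^{\kappa/2}$. Since $d-\kappa\ge2$, the Cauchy--Schwarz inequality in $t_1$ finishes the proof.
\end{proof}

\begin{proposition}\label{propbil}
Let $Q_1,Q_2$ be separated and let $f_i$ be supported in $Q_i\times\Sigma$. If $q>2+\frac2{d-\kappa}$, then $\|\fE f_1\fE f_2\|_{q/2}\lesssim\|f_1\|_2\|f_2\|_2$.
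\end{proposition}

\begin{proof}
Normalize $\|f_i\|_2=1$. For dyadic $h_1,h_2\lesssim1$, let $E$ be the set where $|\fE f_i|\sim h_i$ for $i=1,2$. It suffices to show that
\begin{equation}\label{weak}
|E|\lesssim(h_1h_2)^{-1-\frac1{d-\kappa}}.
\end{equation}
Assume $h_1\ge h_2$ and put $A_i:=h_i^2|E|$. If $A_2\lesssim1$, then $|E|\lesssim h_2^{-2}$. Also $|E|\lesssim h_1^{-2-4/d}$, and the geometric mean of these bounds implies \eqref{weak}.

Otherwise, let $c$ be a small constant and $k_i:=k_{2Q_i,cA_i}$. Let $E'$ be the set of $Y\in E$ with $\int_Ek_2(Y-Z)\,dZ\ge cA_2$. Lemma \ref{lemTT}, applied to $f_2$ and $E\setminus E'$, gives $|E\setminus E'|\lesssim c|E|$, so $|E'|\ge|E|/2$. Applied to $f_1$ and $E'$, it gives a point $X$ with $\int_{E'}k_1(X-Y)\,dY\gtrsim A_1$. Therefore
\[
A_1A_2\lesssim\int_Ek_1*k_2(X-Z)\,dZ\lesssim|E|(A_1A_2)^{(1+\kappa-d)/2},
\]
which rearranges to \eqref{weak}.
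\end{proof}

\section{A multilinear estimate for the determinantal cone}\label{sec4}

Throughout this section $S=\Gamma_n$ and $n\ge4$. Proposition \ref{propbil} misses the exponent $q_0$ in this case. We reach it by using many functions and a stronger norm.

\begin{definition}
A function $f$ is \emph{dominated by} $F\subset[0,1]^d$ if $\|f(u,\cdot)\|_{L^2(\Sigma)}\le\chi_F(u)$ for all $u$.
\end{definition}

\begin{proposition}\label{propmulti}
For every $q>q_0$ there is an integer $J_0$, depending only on $n$ and $q$, with the following property. If $Q_1,\dots,Q_{J_0}$ are pairwise separated cubes, and each $f_i$ is supported in $Q_i\times\Sigma$ and dominated by $F$, then
\[
\big\|\min_i|\fE f_i|\big\|_q\lesssim|F|^{1/q}.
\]
\end{proposition}

\begin{proof}
Fix a small $\eps$ with $1/(2\eps)$ an integer, and take $L\ge(d+1)/\eps$. Let $E$ be a set of finite measure on which every $|\fE f_i|$ is at least $h$, and put $A:=h^2|E|/|F|$. We will show that, for $A$ larger than a constant,
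\begin{equation}\label{goal}
|E|\gtrsim|F|A^{d+1-C\eps},
\end{equation}
where $C$ depends only on $n$. This rearranges to $|E|\lesssim|F|h^{-2-2/(d-C\eps)}$. The same bound is trivial for bounded $A$, because $h\lesssim1$. The proposition follows on summing over dyadic $h$.

In proving \eqref{goal} we may assume that $|E|\le A^{d+1}$. Set
\[
r:=A^{1-\eps},\qquad\eta:=A^{-\frac12+2\eps},\qquad k_i:=k_{3Q_i,r}\cdot\chi_{\{|s-t\psi(x/t)|\le A^\eps\}}.
\]
Then $r\ge\eta^{-2-\eps}$. By the choice of $L$, the truncation changes the integral in Lemma \ref{lemTT} by $O(1)$.

The \emph{direction} of $M=(t,x,s)$ is $(a(M),b(M)):=x/t$. If $k_i(M)>0$, we say that $M$ has \emph{type} $i$; in that case $M=t\,\hat a\otimes\hat b+O(A^\eps)$. An \emph{edge} is a pair $(X,Y)\in E\times E$, and its direction and type are those of $X-Y$. Given a symmetric weight $w\ge0$ on $E\times E$, the \emph{mass} of a set of edges is the integral of $w$ over it, and the \emph{degree} of $X$ is $\int w(X,Y)\,dY$. The mass of a set of paths or trees is the integral over it of the product of the weights of the edges.

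\medskip
\emph{Step 1.} We first construct a graph whose directions are well spread. A \emph{cap} is a cube from a fixed grid of side $\eta$ in $\R^d$. Let $\theta_0:=2^{-1/\eps-2}$.

\begin{lemma}\label{lemspread}
For each $i$ there are an integer $0\le j<1/\eps$ and a symmetric weight $w_i$ such that, with $\mu:=|F|A^{-j\eps}$ and $B:=A^{1+j\eps}$,
\begin{enumerate}
\item[(i)] $w_i(X,Y)\lesssim B^{-1}k_i(X-Y)$;
\item[(ii)] all degrees are at most $1$, and the total mass is at least $\theta_0|E|$;
\item[(iii)] the edges with direction in any one cap have mass $O(A^\eps\eta^d|E|/\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemspread}]
Call $j$ \emph{attained} if there are $G\subset F$ and $E_1\subset E$ such that
\[
|G|\le|F|A^{-j\eps},\qquad|E_1|\ge2^{-j}|E|,\qquad|\fE(\chi_Gf_i)|\ge2^{-j}h\ \text{ on }E_1.
\]
Clearly $0$ is attained. If $1/\eps$ were attained, \eqref{ST} would give $|E|\gtrsim A^{d+2}$, which is false for large $A$. So some $j<1/\eps$ is attained, by $G$ and $E_1$ say, while $j+1$ is not. Consequently, whenever $G'\subset G$ and $|G'|\le\mu A^{-\eps}$,
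\begin{equation}\label{robust}
|\fE(\chi_{G\setminus G'}f_i)|\ge2^{-j-1}h\quad\text{on at least half of }E_1.
\end{equation}

Let $c$ be a small constant. Consider the symmetric weights $v$ on $E_1\times E_1$ such that $0\le v\le k_i(X-Y)$, all degrees are at most $cB$, and, for each cap $\tau$, the edges with direction in $\tau$ have mass at most
\[
cB|E|\,A^\eps|G\cap3\tau|/\mu.
\]
By weak-$*$ compactness one of these weights has maximal total mass. Call a point or a cap \emph{full} if its constraint is an equality. By maximality, $v=k_i(X-Y)$ for almost every edge of $E_1\times E_1$ whose endpoints and cap are not full.

The total mass is at most $cB|E|$. Hence $G':=G\cap\bigcup_{\tau\text{ full}}3\tau$ has measure at most $\mu A^{-\eps}$. Suppose that the full points have measure less than $|E_1|/4$. Then \eqref{robust} holds on a set $E_2$ of non-full points with $|E_2|\ge|E_1|/4$. The function $\chi_{G\setminus G'}f_i$ has squared $L^2$ norm at most $\mu$, and it is supported over caps whose doubles meet no full cap. Lemma \ref{lemTT} on $E_2$, with $\lambda=\eta$, gives
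\[
B=h^2|E|/\mu\lesssim r+cB+1.
\]
This is false when $c$ is small and $A$ is large. So the full points have measure at least $\theta_0|E|$, and $w_i:=v/(cB)$ has the required properties.
\end{proof}

Let $J$ be a large integer, to be chosen in Step 3, and let $J_0:=J/\eps$. At least $J$ of the indices $i$ share the same $j$; relabel them as $1,\dots,J$. Set $w:=J^{-1}\sum_{i\le J}w_i$. This weight satisfies (ii), (iii) and $w\lesssim B^{-1}\sum_ik_i$. In addition, each type contributes at most $1/J$ to each degree. Note that $\mu B^2\ge|F|A^2$.

\medskip
\emph{Step 2.} By Lemma \ref{lemconv}, $k_i*k_j\lesssim r^{2-d}$ for $i\ne j$. We show that one more condition on the middle vertex saves almost a factor of $r$.

\begin{lemma}\label{lemcurve}
Let $i\ne j$, let $D,D'\in\R^{n\times n}$, and let $0<\alpha,\beta\le1$. Let $\mathcal S$ be the set of $M$ for which $M+D'=M_1+M_2$ for some $M_1,M_2$ of different types satisfying
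\begin{align*}
\dist\big(a(M),\lin(a(M_1),a(M_2))\big)&\ge\alpha,\\
\dist\big(b(D-M),\lin(b(M_1),b(M_2))\big)&\ge\beta.
\end{align*}
Then $\int_{\mathcal S}k_i(M)k_j(D-M)\,dM\lesssim A^\eps r^{1-d}(\alpha\beta)^{-1}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemcurve}]
Write $D=(t,x,s)$. Let $M$ and $D-M$ have $t$-entries $t_1$ and $t_2=t-t_1$ and directions $(a,b)$ and $(a',b')$. In \eqref{conv} we use the coordinates $(t_1,a,b')$. The other directions are given by
\begin{equation}\label{others}
b=b'+\frac{x_b-tb'}{t_1},\qquad a'=a+\frac{x_a-ta}{t_2}.
\end{equation}
We have $dx_1=|t_1t_2|^{d/2}\,da\,db'$, and
\[
G=a\otimes x_b+x_a\otimes b'-t\,a\otimes b'
\]
does not depend on $t_1$. Thus \eqref{conv} becomes
\begin{equation}\label{conv2}
\iint\langle s-G(a,b')\rangle^{-L}\,|T(a,b')|\,da\,db',
\end{equation}
where $T(a,b')$ is the set of allowed values of $t_1$. Let $T$ refer to the cubes $5Q_i,5Q_j$ and the thresholds $r/2$, so that \eqref{conv2} is $O(r^{2-d})$.

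The integral in the lemma is bounded by a constant times \eqref{conv2} with $T$ replaced by $T_{\mathcal S}$, the set of $t_1$ arising from some $M\in\mathcal S$ with $k_i(M)k_j(D-M)>0$. If $T_{\mathcal S}(a,b')$ is nonempty, then \eqref{others} shows that $T(a,b')$ contains an interval of length $\gtrsim r$. It therefore suffices to show that $T_{\mathcal S}(a,b')$ has diameter $O(A^\eps/(\alpha\beta))$.

Let $t_1,t_1^*\in T_{\mathcal S}(a,b')$, with corresponding matrices $M,M_1,M_2$ and $M^*,M_1^*,M_2^*$. Since $t_1\hat b=(t,x_b)-t_2\hat b'$, we have
\begin{equation}\label{diff}
(t_1-t_1^*)\,\hat a\otimes\hat b'=M_1+M_2-M_1^*-M_2^*+O(A^\eps).
\end{equation}
The distance from $\hat a$ to the span of $\hat a(M_1),\hat a(M_2)$ is $\gtrsim\alpha$. So there is a vector $\zeta$ orthogonal to that span with $\zeta\cdot\hat a=1$ and $|\zeta|\lesssim1/\alpha$. Similarly, there is $\zeta'$ orthogonal to $\hat b(M_1^*),\hat b(M_2^*)$ with $\zeta'\cdot\hat b'=1$ and $|\zeta'|\lesssim1/\beta$. Multiplying \eqref{diff} by $\zeta^T$ on the left and $\zeta'$ on the right kills the rank-one parts of all four matrices. This leaves $|t_1-t_1^*|\lesssim A^\eps/(\alpha\beta)$.
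\end{proof}

\emph{Step 3.} Next we find a part of the graph in which Lemma \ref{lemcurve} applies to most paths. Let $\alpha,\beta\in\{1,A^{-\eps},A^{-2\eps},\dots,\eta\}$.

An \emph{$(\alpha,\beta,\theta)$-cluster} consists of a set $E'\subset E$ of positive measure and two lines $\ell,\ell'\subset\R^m$ with the following property. If $w'$ is the restriction of $w$ to the edges in $E'\times E'$ whose directions satisfy
\[
\dist(a,\ell)\le10m\alpha,\qquad\dist(b,\ell')\le10m\beta,
\]
then $w'$ has total mass at least $\theta|E'|$. Inside a cluster, all masses refer to $w'$. The set $E$ is a $(1,1,\theta_0)$-cluster.

Since $\alpha,\beta\ge\eta$, the directions in a cluster are covered by caps of total measure $O((\alpha\beta)^{m-1})$. Property (iii) therefore gives
\begin{equation}\label{small}
\theta|E'|\lesssim A^\eps(\alpha\beta)^{m-1}|E|/\mu.
\end{equation}

A path is \emph{proper} if consecutive edges have different types. Consider a proper path of length three whose edges have directions $(a_1,b_1)$, $(a_2,b_2)$, $(a_3,b_3)$. It is \emph{$a$-flat} if $\dist(a_1,\lin(a_2,a_3))\le\alpha A^{-2\eps}$, and \emph{$b$-flat} if $\dist(b_1,\lin(b_2,b_3))\le\beta A^{-2\eps}$.

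\begin{lemma}\label{lemrefine}
There is $c_n>0$, depending only on $n$, such that the following holds when $J\ge1/(c_n\theta^{18})$. If $\alpha>\eta$ and the $a$-flat paths in an $(\alpha,\beta,\theta)$-cluster have mass at least $2^{-8}\theta^6|E'|$, then there is an $(\alpha A^{-\eps},\beta,c_n\theta^{18})$-cluster. The same holds with $a,\alpha$ and $b,\beta$ interchanged.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemrefine}]
In this proof $c$ and $C$ depend only on $n$. Put $\vartheta:=2^{-8}\theta^6$. Call an edge \emph{good} if the pairs of adjacent edges that complete it, as the middle edge, to an $a$-flat path have mass at least $\vartheta/2$. Since degrees are at most $1$, the good edges have mass at least $\vartheta|E'|/2$.

Fix a good edge $(X_1,X_2)$, with direction $(a_2,b_2)$. Each adjacent edge of another type determines a line through $a_2$. In an $a$-flat path the two lines so obtained make an angle at most $\delta$, where $\delta\sim\alpha A^{-2\eps}$, because the cubes are separated. Partition the lines through $a_2$ into cells of diameter about $\delta$, so that each cell is within $\delta$ of at most $C$ cells. Let $\nu_1(\omega)$ and $\nu_2(\omega)$ be the masses of the edges at $X_1$ and $X_2$ whose lines fall in the cell $\omega$. Then
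\[
\sum_\omega\nu_i(\omega)\le1,\qquad\sum_{\dist(\omega,\omega')\le\delta}\nu_1(\omega)\nu_2(\omega')\ge\vartheta/2.
\]
Hence some such pair has $\nu_1(\omega),\nu_2(\omega')\ge\rho:=c\vartheta$. In other words, there is a line $\ell_*$ through $a_2$ such that, at each of $X_1$ and $X_2$, edges of mass at least $\rho$ have $a$-direction within $O(\delta)$ of $\ell_*$.

Measure the distance between lines by the Hausdorff distance of their intersections with a fixed large ball, and put $\alpha':=\alpha A^{-\eps}$. A \emph{wedge} at $X$ is a pair of edges at $X$ of different types; its line is the one through their $a$-directions. As $1/J\le\rho/2$, at each of $X_1$ and $X_2$ there are wedges of mass at least $\rho^2/2$ whose lines are within $O(\delta)$ of $\ell_*$. For large $A$ this distance is at most $\alpha'$.

Let $\mathcal L$ be a maximal $\alpha'$-separated set of lines meeting $[-1,2]^m$. For $\ell\in\mathcal L$, let $E_\ell$ be the set of $X\in E'$ at which the wedges with line within $2\alpha'$ of $\ell$ have mass at least $\rho^2/2$. Each point lies in at most $C\rho^{-2}$ of these sets, so $\sum_\ell|E_\ell|\le C\rho^{-2}|E'|$. By the preceding paragraph, every good edge lies in some $E_\ell\times E_\ell$ and has $a$-direction within $\alpha'$ of that $\ell$. For some $\ell$ with $|E_\ell|>0$, the edges with these two properties thus have mass at least $c\vartheta\rho^2|E_\ell|$. Then $E_\ell$, $\ell$ and $\ell'$ form the required cluster.
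\end{proof}

Define $\theta_{i+1}:=c_n\theta_i^{18}$, where we may assume $c_n\le2^{-8}$, and choose $J\ge1/\theta_{1/\eps+1}$. This choice depends only on $n$ and $\eps$. Starting from $E$, we apply Lemma \ref{lemrefine} repeatedly. After at most $1/\eps$ steps we reach an $(\alpha,\beta,\theta)$-cluster $E'$, with $\theta\gtrsim1$ and $1/J\le2^{-8}\theta^6$, for which one of the following holds:
\begin{enumerate}
\item[(a)] $\min\{\alpha,\beta\}=\eta$;
\item[(b)] the $a$-flat paths and the $b$-flat paths each have mass less than $2^{-8}\theta^6|E'|$.
\end{enumerate}

\medskip
\emph{Step 4.} It remains to count paths in this cluster. Define the symmetric function
\[
\pi(X,Z):=\int w'(X,Y)w'(Y,Z)\,\chi_{\{XYZ\text{ is proper}\}}\,dY.
\]
Then $\int\pi(X,Z)\,dZ\le1$, and $\pi\lesssim B^{-2}r^{2-d}$ by Lemma \ref{lemconv}.

Suppose (a) holds. By the Cauchy--Schwarz inequality, the paths of length two have mass at least $\theta^2|E'|$, and the improper ones have mass at most $|E'|/J$. So $|E'|\lesssim\iint\pi\lesssim|E'|^2B^{-2}r^{2-d}$. Since $m\ge3$, we have $(\alpha\beta)^{m-1}\le\eta^2=A^{-1+4\eps}$. Now \eqref{small} gives
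\[
|E|\gtrsim\mu A^{1-5\eps}|E'|\gtrsim\mu B^2A^{d-1-C\eps}\ge|F|A^{d+1-C\eps}.
\]

Suppose (b) holds, and let $\Delta(X)$ be the degree of $X$. By H\"older's inequality,
\[
\iint w'\le\Big(\iint w'\Delta(X)\Delta(Y)\Big)^{1/3}\Big(\iint\frac{w'}{\Delta(X)}\Big)^{1/3}\Big(\iint\frac{w'}{\Delta(Y)}\Big)^{1/3}.
\]
The last two integrals are at most $|E'|$, so the paths of length three have mass at least $\theta^3|E'|$. The proper ones have mass at least $\theta^3|E'|/2$. By reversing paths, we see that the proper paths $WYXZ$ with $\pi(Y,Z)\le\pi(W,X)$ have mass at least $\theta^3|E'|/4$.

We attach a second branch $YX'$ to these paths. For fixed $W,Y$, let $\nu$ be the measure $w'(Y,X')\,dX'$ restricted to those $X'$ for which $WYX'$ is proper. The set of $X$ such that
\[
\nu\{X':\pi(W,X')\ge\pi(W,X)\}\le\theta^3/8
\]
has $\nu$-measure at most $\theta^3/8$. Discarding the corresponding paths costs mass at most $\theta^3|E'|/8$. Hence the trees $(W,X',Y,X,Z)$ such that $WYXZ$ and $WYX'$ are proper and
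\begin{equation}\label{pop}
\pi(Y,Z)\le\pi(W,X')
\end{equation}
have mass at least $2^{-6}\theta^6|E'|$. Discard those for which $WYXZ$ is $a$-flat, or $X'YXZ$ is improper, or $X'YXZ$ is $b$-flat. By (b), mass at least $2^{-8}\theta^6|E'|$ remains.

We now bound this mass from above, integrating in the order $X$, $Y$, $X'$, and then $W$ and $Z$. By \eqref{pop}, the $X$-integral is at most $\pi(W,X')$. It vanishes unless $M:=Y-W$ belongs to the set $\mathcal S$ of Lemma \ref{lemcurve}, formed with $D=X'-W$, $D'=W-Z$ and the parameters $\alpha A^{-2\eps}$, $\beta A^{-2\eps}$. The $Y$-integral of $w'(W,Y)w'(Y,X')$ over this set, with the two types different, is $O(B^{-2}A^{5\eps}r^{1-d}(\alpha\beta)^{-1})$. The $X'$-integral of $\pi(W,X')$ is at most $1$. Therefore
\[
|E'|\lesssim|E'|^2B^{-2}A^{1-d+C\eps}(\alpha\beta)^{-1}.
\]
Together with \eqref{small}, this gives
\[
|E|\gtrsim\mu B^2A^{d-1-C\eps}(\alpha\beta)^{2-m}\ge|F|A^{d+1-C\eps}.
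\]
Thus \eqref{goal} holds in both cases.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

We now convert the preceding estimates into linear ones, first on the diagonal for $\Gamma_n$ and then on the scaling line in both settings. For a set $\tau\subset\R^d$, write $f_\tau:=\chi_\tau(u)f$.

\begin{proposition}\label{propdiag}
Let $S=\Gamma_n$ with $n\ge4$, and let $q>q_0$. If $f$ is dominated by $F$, then $\|\fE f\|_q\lesssim|F|^{1/q}$.
\end{proposition}

\begin{proof}
Let $\mathcal C(R)$ be the best constant in this inequality on the slab $|t|\le R$. It is finite, by Plancherel's theorem and the trivial $L^\infty$ bound. Take $J_0$ from Proposition \ref{propmulti}, and divide $[0,1]^d$ into cubes $\tau$ of side $1/K$. A \emph{strip} is a set $I\times[0,1]^m$ or $[0,1]^m\times I$, where $I$ is a cube of side $1/K$ from the same grid.

At a given $X$, call $\tau$ significant if $|\fE f_\tau(X)|\ge\frac12K^{-d}|\fE f(X)|$. If there are no $J_0$ pairwise separated significant cubes, then all significant cubes lie in $O(J_0)$ strips. The sum of $\fE f_\tau$ over a union of strips is the sum over the strips minus the sum over their crossings. Consequently,
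\[
|\fE f|^q\le C_K\sum_{\tau_1,\dots,\tau_{J_0}}\min_i|\fE f_{\tau_i}|^q+C\sum_{\text{strips }P}|\fE f_P|^q+C\sum_\tau|\fE f_\tau|^q,
\]
where the first sum is over pairwise separated tuples and $C$ is independent of $K$.

The rescaling \eqref{scale2} maps the slab into itself. It gives
\[
\int_{|t|\le R}|\fE f_P|^q\le K^{-(mq-2m-1)}\mathcal C(R)^q|F\cap P|,
\]
and the same bound for each $\tau$. Since $mq>2m+1$, Proposition \ref{propmulti} and a large choice of $K$ yield $\mathcal C(R)^q\le C_K'+\frac12\mathcal C(R)^q$. Now let $R\to\infty$.
\end{proof}

Define $p=p(q)$ by $\frac1p=1-\frac{d+2}{dq}$. Then $p(q_0)=q_0$, and $2<p<q$ when $q_0<q<2+4/d$.

\begin{proposition}\label{propline}
Let $q_0<q<2+4/d$ and $\gamma>1/p$, in either setting. Suppose that
\begin{equation}\label{hyp}
\|\fE f_1\fE f_2\|_{q/2}\lesssim(|F_1||F_2|)^\gamma
\end{equation}
whenever $f_1,f_2$ are supported over separated cubes and dominated by $F_1,F_2$, uniformly under rescaling. Then $\|\fE f\|_q\lesssim|F|^{1/p}$ for every $f$ dominated by $F$.
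\end{proposition}

\begin{proof}
Begin with $\Gamma_n$. Let $f$ and $g$ be dominated by $F$ and $G$. Apply a Whitney decomposition in each of $a$ and $b$:
\[
\fE f\,\fE g=\sum_{\alpha,\beta}\sum_{\tau\sim\tau'}\fE f_\tau\,\fE g_{\tau'}.
\]
Here $\tau$ and $\tau'$ are products of dyadic cubes of sides $\alpha$ and $\beta$. The relation $\tau\sim\tau'$ implies that corresponding factors are at a distance comparable to their side, and at least ten times it.

For fixed $t$, the Fourier transform of $\fE f_\tau\fE g_{\tau'}$ is supported where
\[
\sigma\in\Sigma+\Sigma,\qquad|\xi_a+\sigma b_\tau|\lesssim\beta,\qquad|\xi_b+\sigma^Ta_\tau|\lesssim\alpha,
\]
with $(a_\tau,b_\tau)$ the center of $\tau$. For fixed $\alpha,\beta$, there are multipliers equal to $1$ on these sets that are affine images of one bump function and have boundedly overlapping supports. Interpolating between $L^1$ and $L^2$, as in \cite[Lemma 6.1]{TVV}, we bound the $L^{q/2}$ norm of the inner sum by the $\ell^{q/2}$ sum of the norms of its terms. By \eqref{scale2} and \eqref{hyp}, each term has norm $O(|\tau|^{2/p-2\gamma}|F\cap\tau|^\gamma|G\cap\tau'|^\gamma)$. The Cauchy--Schwarz inequality then gives
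\begin{equation}\label{whit}
\begin{gathered}
\|\fE f\fE g\|_{q/2}\lesssim\sum_{\alpha,\beta}W_{\alpha,\beta}(F)W_{\alpha,\beta}(G),\\
W_{\alpha,\beta}(F):=|\tau|^{\frac1p-\gamma}\max_\tau|F\cap\tau|^{\gamma-\frac1q}|F|^{\frac1q}.
\end{gathered}
\end{equation}

Let $\omega(y):=y^{1/p-\gamma}\min\{y,1\}^{\gamma-1/q}$. Since $1/q<1/p<\gamma$, this function decays like a power at both $0$ and $\infty$. Let $F_l$ be the set of $(a,b)\in F$ for which the fiber $\{b':(a,b')\in F\}$ has measure in $(2^{-l-1},2^{-l}]$, and put $H_l:=\fE f_{F_l}$. Then
\[
|F_l\cap\tau|\lesssim\min\{\alpha^m,2^l|F_l|\}\min\{\beta^m,2^{-l}\},
\]
and hence
\[
W_{\alpha,\beta}(F_l)\lesssim|F_l|^{1/p}\,\omega\big(\alpha^m2^{-l}/|F_l|\big)\,\omega(2^l\beta^m).
\]
Inserting this into \eqref{whit} and summing, we get, for some $c>0$,
\[
\|H_lH_{l'}\|_{q/2}\lesssim2^{-c|l-l'|}(|F_l||F_{l'}|)^{1/p}.
\]
Because $q\le4$,
\[
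\|\fE f\|_q^q\le\sum_{l_1,\dots,l_4}\int|H_{l_1}H_{l_2}H_{l_3}H_{l_4}|^{q/4}.
\]
In each term, pair the largest index with the smallest and apply the Cauchy--Schwarz inequality. This gives
\[
\|\fE f\|_q^q\lesssim\sum_{l_1,\dots,l_4}2^{-\frac{cq}4\max|l_i-l_j|}\prod_{i=1}^4|F_{l_i}|^{\frac q{4p}}\lesssim\sum_l|F_l|^{q/p}\le|F|^{q/p}.
\]

In the setting of Theorem \ref{thm2}, we use the ordinary Whitney decomposition into cubes $\tau$ of side $\lambda$, together with \eqref{scale1}. The Fourier supports now lie where $|\xi+2\nabla\Phi(u_\tau,\sigma/2)|\lesssim\lambda$. These sets overlap boundedly and are defined by affine functions of $(\xi,\sigma)$, so \eqref{whit} holds with a single parameter. Since $|F\cap\tau|\le\min\{|\tau|,|F|\}$, it gives
\[
\|\fE f\|_q^2\lesssim|F|^{2/p}\sum_\lambda\omega(\lambda^d/|F|)^2\lesssim|F|^{2/p}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
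Necessity was shown in Section \ref{sec2}. We check \eqref{hyp} for all $q$ in an interval $(q_0,q_2)$. Under \eqref{nondeg}, Proposition \ref{propbil} gives it with $\gamma=1/2$ and $q_2=2+4/d$.

For $\Gamma_n$, fix $q_2$ with $2+\frac2{d-1}<q_2<2+\frac4d$, and let $q_0<q_1<q<q_2$. By Proposition \ref{propdiag}, \eqref{hyp} holds at $q_1$ with exponent $1/q_1$. By Proposition \ref{propbil}, it holds at $q_2$ with exponent $1/2$. Write $\frac1q=\frac{1-\vartheta}{q_1}+\frac\vartheta{q_2}$. H\"older's inequality gives \eqref{hyp} at $q$ with $\gamma=\frac{1-\vartheta}{q_1}+\frac\vartheta2$, and
\[
\gamma-\frac1{p(q)}=(1-\vartheta)\Big(\frac1{q_1}-\frac1{p(q_1)}\Big)+\vartheta\Big(\frac12-\frac1{p(q_2)}\Big).
\]
As $q_1\downarrow q_0$, the first term tends to $0$ and the second to a positive number. So $\gamma>1/p(q)$ for a suitable $q_1$.

In both settings, Proposition \ref{propline} now shows that $\fE$ maps $L^{p,1}_uL^2_\sigma$ to $L^q$ for $q_0<q<q_2$ and $p=p(q)$. Since $p<q$, real interpolation replaces $L^{p,1}$ by $L^p$. Since $p>2$, it follows that $\fE$ is of strong type $(p,q)$. Interpolation with the bound $L^1\to L^\infty$ gives the rest of the scaling line, and H\"older's inequality gives the rest of \eqref{range}.
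\end{proof}

\begin{remark}\label{rem3}
The hypothesis $n\ge4$ was used only in case (a) of Step 4. When $n=3$, that case yields \eqref{goal} with $d+\frac12$ in place of $d+1$. The proof of Proposition \ref{propdiag} then applies for $q>18/7$, whereas the conjectured range for $\Gamma_3$ is $q>5/2$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Barcelo} B. Barcel\'o, \emph{On the restriction of the Fourier transform to a conical surface}, Trans. Amer. Math. Soc. 292 (1985).
\bibitem{Barron} A. Barron, \emph{Restriction estimates for hyperbolic paraboloids in higher dimensions via bilinear estimates}, arXiv:2002.09001.
\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem{Bruce} B. B. Bruce, \emph{Fourier restriction to a hyperbolic cone}, J. Funct. Anal. 279 (2020).
\bibitem{Christ} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Internat. Math. Res. Notices (1998).
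\bibitem{CS} S. Craig and B. Stovall, \emph{End-line Fourier restriction for hyperbolic surfaces in three dimensions}, arXiv:2611.17553.
\bibitem{DW} C. Demeter and S. Wu, \emph{Restriction and decoupling estimates for the hyperbolic paraboloid in $\R^3$}, preprint.
\bibitem{Greenleaf} A. Greenleaf, \emph{Principal curvature and harmonic analysis}, Indiana Univ. Math. J. 30 (1981).
\bibitem{GLX} S. Guo, D. Liu and Y. Xi, \emph{Restriction estimates for surfaces with negative curvature in $\R^3$}, arXiv:2606.16766.
\bibitem{HI} J. Hickman and M. Iliopoulou, \emph{Sharp $L^p$ estimates for oscillatory integral operators of arbitrary signature}, Math. Z. 301 (2022).
\bibitem{KZ} N. H. Katz and J. Zahl, \emph{A Kakeya maximal function estimate in four dimensions using planebrushes}, Rev. Mat. Iberoam. 37 (2021).
\bibitem{Lee} S. Lee, \emph{Bilinear restriction estimates for surfaces with curvatures of different signs}, Trans. Amer. Math. Soc. 358 (2006).
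\bibitem{LV} S. Lee and A. Vargas, \emph{Restriction estimates for some surfaces with vanishing curvatures}, J. Funct. Anal. 258 (2010).
\bibitem{Li} Z. Li, \emph{Restriction estimates for hyperbolic paraboloids in higher dimensions}, arXiv:2407.08549.
\bibitem{Nicola} F. Nicola, \emph{Slicing surfaces and the Fourier restriction conjecture}, Proc. Edinb. Math. Soc. 52 (2009).
\bibitem{OW} Y. Ou and H. Wang, \emph{A cone restriction estimate using polynomial partitioning}, arXiv:1704.05485.
\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{Stovall} B. Stovall, \emph{Scale-invariant Fourier restriction to a hyperbolic surface}, Anal. PDE 12 (2019).
\bibitem{TVV} T. Tao, A. Vargas and L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. 11 (1998).
\bibitem{Tomas} P. A. Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. 81 (1975).
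\bibitem{Vargas} A. Vargas, \emph{Restriction theorems for a surface with negative curvature}, Math. Z. 249 (2005).
\bibitem{Wang} X. Wang, \emph{Restriction estimates using multilinear Kakeya}, arXiv:2610.17752.
\bibitem{Wolff} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. 153 (2001).
\end{thebibliography}
\end{document}
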